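\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oof}{\mathcal{O}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\topv}{\operatorname{top}}
\renewcommand{\phi}{\varphi}

\title{Subexponential Algorithms for First-Order Problems\\ on Sparse Graph Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many parameterized graph problems ask for a set of $k$ vertices that satisfies a fixed first-order formula and, possibly, is connected. All of them are fixed-parameter tractable on nowhere dense classes, but the meta-theorems which show this give no useful bound on the dependence on $k$. As our main result, we prove that on every class excluding a minor, every such problem can be solved in time $2^{\Oof(\sqrt k\log^2k)}\cdot n^{\Oof(1)}$. The algorithm is deterministic, finds solutions of minimum weight and counts solutions exactly. Under the Exponential Time Hypothesis, its exponent is optimal up to the logarithmic factor.

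We then follow the parameter dependence up the hierarchy of sparse classes. On classes of polynomial expansion all these problems can be solved in time $2^{\Oof(k\log k)}\cdot n^{\Oof(1)}$, and under the same hypothesis $2^{o(k)}\cdot n^{\Oof(1)}$ is impossible already for linear expansion. Finally, unless $\mathrm{FPT}=\mathrm{W}[1]$, no computable bound is valid for all classes of bounded expansion, and hence none is valid for all nowhere dense classes.
\end{abstract}

\section{Introduction}

A dominating set of a graph is a set $X$ of vertices that satisfies the first-order formula $\forall y\,(X(y)\vee\exists x\,(X(x)\wedge E(x,y)))$, and \textsc{Dominating Set} asks for such a set of a given size~$k$. The formula does not depend on $k$. Independent sets, induced matchings and distance-$r$ dominating sets for fixed $r$ are described in the same way. If we may also require $X$ to be connected, we obtain problems such as \textsc{Connected Dominating Set} and \textsc{Steiner Tree}. We study all these problems at once. A \emph{coloured graph} is a graph with a fixed number of unary predicates.

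\begin{definition}\label{def:problem}
A \emph{first-order problem} consists of a first-order sentence $\phi(X_1,\dots,X_s)$ about coloured graphs with additional unary predicates $X_1,\dots,X_s$, and a set $I\subseteq\{1,\dots,s\}$. An instance is a coloured $n$-vertex graph $G$ with numbers $k_1,\dots,k_s$, and the parameter is $k=\sum_ik_i$. A \emph{solution} is a tuple $\bar X$ of vertex sets such that $|X_i|=k_i$ for all $i$, $G\models\phi(\bar X)$, and $G[X_i]$ has at most one component for all $i\in I$. To \emph{evaluate} the problem means to compute
\[
\sum_{\bar X\text{ a solution}}\ \prod_{i=1}^s\ \prod_{v\in X_i}\omega_i(v)
\]
for given weights $\omega_i(v)$ in a commutative semiring, whose operations have unit cost.
\end{definition}

Over the integers, evaluation counts the solutions. Over the $(\min,+)$-semiring it gives the minimum weight of a solution, and such a solution can be traced back through the computation.

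On general graphs these problems are intractable, so one restricts the input to a sparse class. A graph $H$ is a \emph{minor} of $G$ if there are disjoint connected subgraphs of $G$, one \emph{branch set} for each vertex of $H$, such that the branch sets of adjacent vertices are joined by an edge. It is a \emph{depth-$r$ minor} if the branch sets can be chosen with radius at most $r$.

\begin{definition}[Ne\v{s}et\v{r}il and Ossona de Mendez]
For a class $\CCC$, let $\nabla_r(\CCC)$ be the supremum of $|E(H)|/|V(H)|$ over all depth-$r$ minors $H$ of graphs in $\CCC$. The class has \emph{bounded expansion} if $\nabla_r(\CCC)$ is finite for all $r$, and \emph{polynomial expansion} if $\nabla_r(\CCC)$ is bounded by a polynomial in~$r$. It is \emph{nowhere dense} if for every $r$ some clique is not a depth-$r$ minor of any graph in $\CCC$.
\end{definition}

Excluding a minor, polynomial expansion, bounded expansion and nowhere denseness are increasingly general properties. Among subgraph-closed classes, polynomial expansion is equivalent to having strongly sublinear separators~\cite{DN}.

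First-order model checking is fixed-parameter tractable on classes of bounded expansion~\cite{DKT}, on nowhere dense classes~\cite{GKS} and, by a recent result, on monadically dependent classes~\cite{DMT}. On all these classes the existence of a solution can therefore be decided in time $f(k)\cdot n^{\Oof(1)}$. To see this one writes a sentence with $k$ quantifiers, and the dependence of model checking on the sentence is non-elementary even on trees, under standard assumptions~\cite{FG}. Kreutzer, Rabinovich and Siebertz~\cite{KRS} proved polynomial bounds for uniform quasi-wideness in order to obtain better functions $f$ on nowhere dense classes. They derived a polynomial kernel for \textsc{Distance-$r$ Dominating Set}, later improved to an almost linear one~\cite{Eick}, and an algorithm with $f(k)=2^{k^{\Oof(1)}}$ for \textsc{Connected Dominating Set}. They suggested that further problems should allow such an improvement. This raises the question which function $f$ suffices for \emph{all} first-order problems on a given sparse class.

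For classes excluding a minor, much work has gone into algorithms whose exponent is about $\sqrt k$. Bidimensionality~\cite{DFHT} provides them when a large grid minor settles the instance. It does not count solutions, and it does not apply in general to weighted, coloured or directed problems. Fomin et al.~\cite{FLMPPS} introduced pattern covering, which gives randomised algorithms for connected patterns in apex-minor-free graphs. Nederlof~\cite{Ned} showed how to detect and count patterns deterministically in planar graphs. Marx, Pilipczuk and Pilipczuk~\cite{MPP} extended pattern covering to disconnected patterns and to all classes excluding a minor. Their method is randomised, and its version for problems that involve the neighbourhood of the pattern assumes an excluded minor of the form $K_{h,3}$.

\paragraph{Our contributions.}
Our main result, proved in Section~\ref{sec:algorithm}, is that the square root in the exponent is available for every first-order problem. In all running times the constants may depend on the problem and the class, but the exponent of $n$ is an absolute constant.

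\begin{theorem}\label{thm:main}
Let $\CCC$ be a class of graphs excluding a minor. Every first-order problem can be evaluated on $\CCC$ by a deterministic algorithm in time $2^{\Oof(\sqrt k\log^2k)}\cdot n^{\Oof(1)}$.
\end{theorem}

Under the Exponential Time Hypothesis (ETH), \textsc{Vertex Cover} on planar graphs cannot be solved in time $2^{o(\sqrt k)}\cdot n^{\Oof(1)}$~\cite{CJ}, so only the logarithmic factor can be improved.

Sets of edges and directed graphs are covered as well. We subdivide each edge twice and colour the new vertices to record its direction, which creates no $K_h$-minor for $h\geq4$. Hence, in the stated time, we can count the directed paths, directed cycles, matchings, independent sets or connected distance-$r$ dominating sets of size $k$ in a minor-free graph. We can also do local search for any property that is first-order definable: given a set $S$ as a colour, we find the cheapest set with the property that differs from $S$ in $k$ vertices. To the best of our knowledge, no subexponential algorithm for all first-order problems was known even on planar graphs, and no subexponential parameterized algorithm was known for counting $k$-paths on all minor-free classes.

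In Section~\ref{sec:beyond} we turn to larger classes, where we obtain a single exponential bound.

\begin{theorem}\label{thm:poly}
Let $\CCC$ be a class of polynomial expansion. Every first-order problem can be evaluated on $\CCC$ by a deterministic algorithm in time $2^{\Oof(k\log k)}\cdot n^{\Oof(1)}$.
\end{theorem}

One might expect strongly sublinear separators to give a subexponential bound here. They do not. One step further up, no general bound exists at all. In particular, the bound $2^{k^{\Oof(1)}}$ of~\cite{KRS} does not extend to all first-order problems on nowhere dense classes.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item Assuming ETH, there are a first-order problem and a class $\CCC$ with $\nabla_r(\CCC)=\Oof(r)$ on which the existence of a solution cannot be decided in time $2^{o(k)}\cdot n^{\Oof(1)}$.
\item Assuming $\mathrm{FPT}\neq\mathrm{W}[1]$, there is a first-order problem such that for every computable function $f$, on some class of bounded expansion the existence of a solution cannot be decided in time $f(k)\cdot n^{\Oof(1)}$.
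\end{enumerate}
\end{theorem}

\begin{corollary}\label{crl:dichotomy}
Assume ETH and let $\CCC$ be closed under topological minors. Then every first-order problem can be decided on $\CCC$ in time $2^{o(k)}\cdot n^{\Oof(1)}$ if, and only if, $\CCC$ excludes a minor.
\end{corollary}

The proof of Theorem~\ref{thm:main} has three parts. A formula $\phi(\bar X)$ speaks about the whole graph, but we show in Section~\ref{sec:cert} that every solution has a \emph{unique} certificate on $\Oof(k)$ vertices, which can be checked along the edges between these vertices. This builds on quantifier elimination over bounded depth forests~\cite{DKT,PST}; compare also the treatment of updates in~\cite{Tor}. In Section~\ref{sec:sep} we compute a short list of balanced separators that meets every set of $k$ vertices in $\Oof(\sqrt k)$ vertices on average. Here we adapt the argument of Alon, Seymour and Thomas~\cite{AST} and combine it with multiplicative weights. The aim of making separators sparse on an unknown set comes from~\cite{FLMPPS,Ned,MPP}, but we use no result of these papers. The third part makes counting possible. Each certificate selects one separator from the list by a few linear inequalities, and dynamic programming can verify these inequalities without knowing the certificate. In this way every solution is produced exactly once.

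\section{Cascades and Local Certificates}\label{sec:cert}

\paragraph{Graphs.}
Graphs are finite and simple, $N(v)$ is the open neighbourhood of $v$, logarithms have base $2$, and $[m]=\{1,\dots,m\}$. A vertex set is \emph{connected} if it induces a connected graph. For a numerical function $\beta$ on vertices we write $\beta(A)=\sum_{v\in A}\beta(v)$.

In a rooted forest, roots have depth $1$ and every vertex is its own ancestor. An \emph{elimination forest} of $G$ is a rooted forest on $V(G)$ in which the ends of every edge of $G$ are in the ancestor relation. Every non-empty connected set $C$ then contains a vertex $\topv(C)$ that is an ancestor of all of $C$. The \emph{treedepth} of $G$ is the least depth of an elimination forest. A depth-first search forest is an elimination forest and a subgraph of $G$. If $G$ has treedepth at most $p$, then it has no path on $2^p$ vertices, so such a forest has depth less than $2^p$.

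\begin{theorem}[Ne\v{s}et\v{r}il and Ossona de Mendez \cite{NO}]\label{thm:ltd}
For every class $\CCC$ of bounded expansion and every $p$ there are a number $c$ and a linear time algorithm that colours a given $G\in\CCC$ with $c$ colours so that any $p$ colour classes induce a graph of treedepth at most $p$.
\end{theorem}

\paragraph{Local problems.}
Fix a finite alphabet $\Sigma$. A \emph{labelling} of $G$ is a partial map $f$ from $V(G)$ to $\Sigma$, and $|f|$ is the size of its domain. For $Y\subseteq V(G)$, the vector $\#_f(Y)\in\N^\Sigma$ records how often each label occurs in $Y$.

\begin{definition}
A \emph{local problem} on $G$ with bound $k$ is given by sets $A_v\subseteq\Sigma\times\{0,\dots,k\}^\Sigma$ for $v\in V(G)$ and a set $A\subseteq\N^\Sigma$ of vectors of sum at most $k$. A labelling $f$ is a \emph{solution} if $\#_f(V(G))\in A$ and $\bigl(f(v),\#_f(N(v))\bigr)\in A_v$ for all $v\in\dom f$.
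\end{definition}

The essential feature is that unlabelled vertices impose no condition. The goal of this section is the following reduction.

\begin{theorem}\label{thm:cert}
Let $\CCC$ be a class of bounded expansion and let $\phi(X_1,\dots,X_s)$ be a first-order sentence. There are a number $c$, an alphabet $\Sigma$ and sets $\Sigma_1,\dots,\Sigma_s\subseteq\Sigma$ with the following property. Given a coloured graph $G\in\CCC$ and $k_1,\dots,k_s$ with sum $k\geq 2$, one can compute in time $k^{\Oof(1)}\cdot n$ a local problem on $G$ with bound $ck$ such that
\[
f\mapsto\bigl(f^{-1}(\Sigma_1),\dots,f^{-1}(\Sigma_s)\bigr)
\]
is a bijection from its solutions onto the tuples $\bar X$ with $G\models\phi(\bar X)$ and $|X_i|=k_i$ for all $i$.
\end{theorem}

\paragraph{Cascades.}
A \emph{cascade} on $G$ is a sequence $F_1,\dots,F_\ell$ of depth-first search forests of induced subgraphs of $G$, with a \emph{cap} $p_j\in\N$ for each $F_j$. For $v\in V(F_j)$, let $\gamma_j(v)$ consist of the depth of $v$ in $F_j$ and the set of depths of those ancestors of $v$ that are adjacent to $v$ in $G$.

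For a tuple $\bar X$ we define labels $\lambda_0,\dots,\lambda_\ell$ on all of $V(G)$. The label $\lambda_0(v)$ lists the colours of $v$ and the sets $X_i$ containing $v$. For $j\geq1$ let
\[
\lambda_j(v)=\begin{cases}
\bigl(\lambda_{j-1}(v),\gamma_j(v),M_j(v)\bigr)&\text{if }v\in V(F_j),\\
\bigl(\lambda_{j-1}(v),\bot\bigr)&\text{otherwise,}
\end{cases}
\]
where $M_j(v)$ is the multiset of the $\lambda_j$-labels of the children of $v$ in $F_j$, with multiplicities above $p_j$ reduced to $p_j$. Note that $\lambda_j(v)$ determines all earlier labels of $v$. Note also that, among the neighbours of $v\in V(F_j)$ in $G$, its parent and its children are exactly the vertices of $F_j$ whose depth is smaller, respectively larger, by one.

A \emph{scheme} for $\CCC$ is a linear time algorithm that computes a cascade on each $G\in\CCC$, where the length, the caps and a bound on the depths do not depend on $G$. The forests do not depend on $\bar X$, and the labels range over finite sets determined by the scheme. A \emph{flag} is a statement of the form ``at least $i$ vertices have $\lambda_j$-label $a$''. A formula is \emph{simple} if it is built with $\wedge$, $\vee$ and $\exists$ from the atoms $E(x,y)$, $x=y$, $\lambda_j(x)=a$, from flags, and from their negations. Equivalence of formulas refers to all non-empty coloured $G\in\CCC$ and all $\bar X$.

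\begin{lemma}\label{lem:negation}
Let $\CCC$ have bounded expansion and let $\theta(\bar x)$ be a simple formula over a scheme for $\CCC$. The scheme can be extended by further forests so that $\neg\theta$ is equivalent to a simple formula. If $\theta$ has no free variables, then this formula can be chosen as a Boolean combination of flags.
\end{lemma}

\begin{proof}
Write $\theta=\exists\bar y\,\theta_0(\bar x,\bar y)$ with $\theta_0$ quantifier-free, and let $p\geq1$ bound the number of variables. Take a colouring from Theorem~\ref{thm:ltd}, with $c\geq p$. For every set of $p$ colours, append to the cascade a depth-first search forest of the subgraph induced by these colours, with cap $p$. Any $p$ vertices lie in a common new forest. Hence $\theta(\bar u)$ holds if, and only if, for some new forest $F_j$ the following statement $\theta_j(\bar u)$ holds: $\bar u$ lies in $F_j$, and $\theta_0(\bar u,\bar v)$ is true for some $\bar v$ in $F_j$. It suffices to treat each $\theta_j$ separately.

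The \emph{closure} of a tuple $\bar u$ in $F_j$ is the subforest formed by the ancestors of its entries. The \emph{shape} of $\bar u$ is the isomorphism type of the closure, labelled by $\lambda_j$ and with $\bar u$ marked. It determines equalities, earlier labels and, through $\gamma_j$, adjacencies among the entries. There are finitely many shapes of tuples of length at most $p$. Each is defined by a simple formula, which quantifies the ancestors and tests their labels, their distinctness and the edges to their parents.

Suppose that $\bar u$ and $\bar u'$, possibly in different graphs, have the same shape and length less than $p$, and that the two forests have the same multiset of root labels up to the cap $p$. We claim that for every $v$ in the first forest there is a $v'$ such that $\bar uv$ and $\bar u'v'$ have the same shape. This is clear if $v$ lies in the closure of $\bar u$. Otherwise let $z$ be the highest ancestor of $v$ outside this closure. It is a root or a child of a vertex of the closure. Fewer than $p$ of its siblings, counting roots as siblings, belong to the closure. As the capped multisets agree, the corresponding place in the second forest has a vertex $z'$ outside the closure of $\bar u'$ with the same label as $z$. From $z'$ we descend, copying the labels on the path from $z$ to $v$. This gives $v'$.

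By the claim, for $\bar u$ in $F_j$ the truth of $\theta_j(\bar u)$ depends only on the shape of $\bar u$, on the flags in $\theta_0$, and on the flags that count root labels of $F_j$ up to $p$. So $\neg\theta_j(\bar x)$ says that some entry of $\bar x$ is outside $F_j$, or that one of finitely many combinations of a shape and flag values occurs. This is a simple formula. If $\bar x$ is empty, only the flags remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Atomic formulas are equivalent to simple ones, and simple formulas are closed under $\vee$ and $\exists$. By induction on $\phi$ and Lemma~\ref{lem:negation}, there is a scheme over which $\phi$ is equivalent to a Boolean combination of flags. Compute its cascade $F_1,\dots,F_\ell$ on $G$, together with the \emph{default labels} $\lambda_j^\circ$, which are the labels for $\bar X=(\emptyset,\dots,\emptyset)$.

Given $\bar X$, let $Z_0=\bigcup_iX_i$, and obtain $Z_j$ from $Z_{j-1}$ by adding all ancestors in $F_j$ of vertices of $Z_{j-1}$. Then $|Z_\ell|\leq ck$ for a constant $c$. If $v\notin Z_j$, then neither $v$ nor any of its descendants in $F_j$ lies in $Z_{j-1}$. By induction on $j$ it follows that
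\begin{equation}\label{eq:default}
\lambda_j(v)=\lambda_j^\circ(v)\qquad\text{for all }v\notin Z_j.
\end{equation}
The \emph{certificate} of $\bar X$ is the labelling with domain $Z_\ell$ that maps $v$ to the triple consisting of the least $j$ with $v\in Z_j$, the label $\lambda_\ell(v)$ and the label $\lambda^\circ_\ell(v)$. Let $\Sigma$ be the set of all conceivable triples, and let $\Sigma_i$ consist of those whose second entry records membership in $X_i$.

An arbitrary labelling $f$ claims sets $X_i$, sets $Z_0\subseteq\dots\subseteq Z_\ell=\dom f$ and labels $\lambda_j$, where we use the default labels outside $\dom f$. For $v\in\dom f$ we impose the following conditions on these claims.
\begin{enumerate}
\item The third entry of $f(v)$ is $\lambda_\ell^\circ(v)$. The second entry correctly records the colours of $v$, the forests containing $v$ and the values $\gamma_j(v)$.
\item We have $v\in Z_0$ exactly if $v$ lies in some $X_i$. For $j\geq1$ we have $v\in Z_j$ exactly if $v\in Z_{j-1}$ or $v$ has a child in $F_j$ that lies in $Z_j$.
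\item If $v\in Z_j$ has a parent in $F_j$, then this parent lies in $Z_j$.
\item If $v\in V(F_j)$, then $M_j(v)$ is the capped multiset of the claimed $\lambda_j$-labels of its children.
\end{enumerate}
The certificate of $\bar X$ satisfies these conditions. Conversely, conditions 2 and 3 force the claimed sets $Z_j$ to be those defined by the claimed $\bar X$. By \eqref{eq:default}, the claimed labels are then correct outside $Z_\ell$. They are correct inside $Z_\ell$ by conditions 1 and 4, using induction on $j$ and on the height in $F_j$. So the conditions hold exactly for the certificates.

It remains to see that they define a local problem. Condition 1 depends only on $v$ and $f(v)$. Once it holds everywhere, the labels identify the parent and the children of $v$ among its neighbours in $\dom f$. The number of children with claimed label $a$ is the precomputed number of children with default label $a$, minus the number of those in $\dom f$, plus the number of children in $\dom f$ with claimed label $a$. Hence conditions 2--4 depend only on $v$, $f(v)$ and $\#_f(N(v))$, and they define $A_v$. In the same way, $\#_f(V(G))$ determines all flags and the sizes $|X_i|$. We let $A$ consist of the vectors of sum at most $ck$ for which $\phi$ is true and $|X_i|=k_i$ for all $i$.
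\end{proof}

\section{Separators That Are Sparse on Every Small Set}\label{sec:sep}

In this section all graphs have at most $n$ vertices, where $n\geq2$. We fix an integer $\kappa\geq2$ with $k=\kappa^2\leq4n$, and we let $m$ be the least power of two with $m\geq8k\log n$.

Let $H$ be a graph and $T\subseteq V(H)$. A vertex set is \emph{heavy} if it contains more than $|T|/2$ vertices of $T$. A set $Y$ \emph{splits} $T$ if no component of $H-Y$ is heavy. Our separators have two parts. The first part is small and will become a boundary in dynamic programming. The second part may be large, but it will avoid the solution and can be deleted.

\begin{theorem}\label{thm:spread}
Let $H$ be $K_h$-minor-free, $h\geq2$, and let $T\subseteq V(H)$. In polynomial time one can compute pairs $(S_j,D_j)$ of disjoint vertex sets, for $j\in[m]$, such that $S_j\cup D_j$ splits $T$, $|S_j|\leq51h^3k$, and for every set $Z$ of at most $k$ vertices
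\[
\frac1m\sum_{j=1}^m|Z\cap S_j|\leq6h^2\kappa
\qquad\text{and}\qquad
\frac1m\sum_{j=1}^m|Z\cap D_j|\leq\frac14 .
\]
\end{theorem}

We first construct one separator that is good for given weights. In the next two lemmas, $R$ is a positive integer, and $a\colon V(H)\to[0,1]$ and $\beta\colon V(H)\to\N$ are given, with $a$ rational and $a(V(H))\leq k$. The lemmas follow the two steps of the proof in~\cite{AST}.

\begin{lemma}\label{lem:walk}
Given $A_1,\dots,A_p\subseteq V(H)$ with $1\leq p\leq h$, one can find in polynomial time
\begin{enumerate}
\item[(i)] a connected set $P$ meeting every $A_i$, with $|P|\leq R$ and $a(P)\leq\kappa$, or
\item[(ii)] sets $F$ and $D$ with $|F|\leq3h\kappa$ and $\beta(D)\leq3h\beta(V(H))/R$, such that no component of $H-(F\cup D)$ meets every $A_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a directed graph on $V(H)\times[p]$. It has arcs from $(u,i)$ to $(v,i)$ whenever $u$ and $v$ are adjacent, and from $(v,i)$ to $(v,i+1)$ whenever $v\in A_{i+1}$. The sources are the nodes of $A_1\times\{1\}$, and the sinks are those of $A_p\times\{p\}$. Give $x=(v,i)$ the length $\ell(x)=a(v)/\kappa+1/R$. Let $d(x)$ be the least total length of a path from a source to $x$, including both ends. If $d(x)\leq1$ for a sink $x$, then the projection of such a path to $H$ satisfies~(i).

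Otherwise choose $\vartheta\in(0,1]$ uniformly at random. Call $x$ \emph{cut} if $d(x)-\ell(x)<\vartheta\leq d(x)$. On every path from a source to a sink, the first node with $d(x)\geq\vartheta$ is cut. For each cut node $x=(v,i)$, put $v$ into $D$ if $\vartheta>d(x)-1/R$, and into $F$ otherwise. A component of $H-(F\cup D)$ meeting every $A_i$ would give a path from a source to a sink with no cut node, so there is no such component.

A node $(v,i)$ contributes to $F$ with probability at most $a(v)/\kappa$, and to $D$ with probability at most $1/R$. Thus the expectations of $|F|$ and $\beta(D)$ are at most $h\kappa$ and $h\beta(V(H))/R$. By Markov's inequality, some $\vartheta$ satisfies both bounds in~(ii). There are only $\Oof(pn)$ different outcomes, and we try them all.
\end{proof}

\begin{lemma}\label{lem:ast}
If $H$ is $K_h$-minor-free and $T\subseteq V(H)$, then one can find in polynomial time sets $P$, $F$ and $D$ whose union splits $T$, with
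\[
|P|\leq hR,\qquad a(P)\leq h\kappa,\qquad|F|\leq3h^2\kappa,\qquad\beta(D)\leq3h^2\beta(V(H))/R.
\]
\end{lemma}

\begin{proof}
Call a set \emph{light} if it is contained in a set $P$, or in a set $F\cup D$, that obeys the numerical bounds of Lemma~\ref{lem:walk}. It suffices to split $T$ by a union of at most $h$ light sets.

We maintain disjoint, pairwise adjacent connected sets $C_1,\dots,C_p$, light sets $Y_i\subseteq C_i$, and a heavy component $K$ of $H-\bigcup_iY_i$ that is disjoint from all $C_i$. As $H$ is $K_h$-minor-free, $p<h$. We start with $p=0$; if $H$ has no heavy component, there is nothing to do. Whenever some $C_i$ has no neighbour in $K$, we drop $C_i$ and $Y_i$, and $K$ remains a component.

Otherwise let $A_i\neq\emptyset$ be the set of neighbours of $C_i$ in $K$, and apply Lemma~\ref{lem:walk} to $H[K]$. If $p=0$, we apply it with the single set $K$. Let $Q$ be the resulting set $P$ or $F\cup D$. If $H[K]-Q$ has no heavy component, then $Q\cup\bigcup_iY_i$ splits $T$ and we stop. So let $K'$ be its heavy component. In case~(i) we add $C_{p+1}=Y_{p+1}=Q$ and replace $K$ by $K'$.

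In case~(ii) we have $p\geq1$, and $K'$ misses some $A_i$. Thus $C_i$ has no neighbour in $K'$. Let $C_i'$ be the component of $H-(K'\cup\bigcup_{j\neq i}C_j)$ that contains $C_i$, and let $Y_i'=Q\cap C_i'$. We claim that every edge $uv$ with $u\in K\setminus C_i'$ and $v\notin K\setminus C_i'$ has $v\in Y_i'\cup\bigcup_{j\neq i}Y_j$. Indeed, suppose that $v$ lies in no $Y_j$ with $j\neq i$. Then $v\in Y_i$ or $v\in K\cap C_i'$, so $v\in C_i'$. Since $u$ is adjacent to $C_i'$ but lies neither in $C_i'$ nor in any $C_j$, we have $u\in K'$. Hence $v\notin C_i$, so $v$ is a neighbour of $K'$ in $K\setminus K'$. Therefore $v\in Q$, which proves the claim.

Replace $C_i$ and $Y_i$ by $C_i'$ and $Y_i'$. By the claim, the new heavy component, which contains $K'$, lies in $K\setminus C_i'$. The invariant is restored, and $K$ has become smaller because $A_i\subseteq C_i'$. Every step shrinks $K$ or drops a set, so there are $\Oof(n)$ steps.
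\end{proof}

To pass from weights to a list of separators, we use the standard doubling argument~\cite{AHK}.

\begin{lemma}\label{lem:double}
Let $Y_1,\dots,Y_m$ be subsets of a set $V$ of size at most $n$, and define the \emph{doubling weights} $\beta_j(v)=2^{|\{i<j\,:\,v\in Y_i\}|}$. If $\beta_j(Y_j)\leq\eta\beta_j(V)$ for all $j$, then $\frac1m\sum_j|Z\cap Y_j|\leq\frac18+2\eta k$ for every set $Z$ of size at most $k$.
\end{lemma}

\begin{proof}
We have $\beta_{m+1}(V)\leq n(1+\eta)^m$. So every element lies in at most $\log n+2\eta m$ of the sets. Sum over $Z$ and use $m\geq8k\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Let $V=V(H)$ and $R=48h^2k$. We construct sets $P_j^-$ and $D_j$ for $j=1,\dots,m$ in turn. Let $\alpha_j$ and $\beta_j$ be the doubling weights of these two sequences. In round $j$ apply Lemma~\ref{lem:ast} with $\beta_j$ and
\[
a_j(v)=\min\{1,\ k\alpha_j(v)/\alpha_j(V)\},
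\]
obtaining $P_j$, $F_j$ and $D_j$. Let $S_j=(P_j\cup F_j)\setminus D_j$ and $P_j^-=\{v\in P_j:a_j(v)<1\}$. Then $|S_j|\leq51h^3k$.

We have $\beta_j(D_j)\leq\beta_j(V)/(16k)$, so Lemma~\ref{lem:double} gives the bound for the sets $D_j$. From $a_j(P_j)\leq h\kappa$ we get $|P_j\setminus P_j^-|\leq h\kappa$ and $\alpha_j(P_j^-)\leq(h/\kappa)\,\alpha_j(V)$. By Lemma~\ref{lem:double}, the average of $|Z\cap S_j|$ is at most $3h^2\kappa+h\kappa+\frac18+2h\kappa\leq6h^2\kappa$. All numbers have $\Oof(m)$ bits.
\end{proof}

We also need a decomposition of the whole graph, for which factors of $\log n$ are harmless. The next lemma is a variant of results of Dvo\v{r}\'ak~\cite{Dvo}, with a short list of deleted sets. Its proof uses the ball growing of Plotkin, Rao and Smith~\cite{PRS}.

\begin{lemma}\label{lem:forests}
Let $\CCC$ have polynomial expansion. There is a number $w=(k\log n)^{\Oof(1)}$ such that for $G\in\CCC$ one can compute in polynomial time sets $D_1,\dots,D_m$ and, for each $j$, an elimination forest of $G-D_j$ of depth at most $w$, with $\frac1m\sum_j|Z\cap D_j|\leq\frac14$ for every set $Z$ of at most $k$ vertices.
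\end{lemma}

\begin{proof}
By Lemma~\ref{lem:double}, it suffices to find for given weights $\beta\colon V(G)\to[2^m]$ one such set $D$ with $\beta(D)\leq\beta(V(G))/(16k)$. Let $L=\lfloor\log n\rfloor+1$, $R=16kL$ and $\rho=R(m+L)$.

Let $H$ be a connected induced subgraph of $G$. We split $T=V(H)$ by a set $S\cup D$ with $|S|\leq\rho^{\Oof(1)}$ and $\beta(D)\leq\beta(V(H))/R$. We maintain $D$, disjoint pairwise adjacent connected sets $C_1,\dots,C_p$ of radius at most $2\rho$ with union $S$, and the heavy component $K$ of $H-(S\cup D)$. We stop when there is no heavy component. The sets $C_i$ form a depth-$2\rho$ clique minor, so $p\leq2\nabla_{2\rho}(\CCC)+1$. As before, sets without a neighbour in $K$ are dropped.

If $H[K]$ has diameter at most $2\rho$, we add a new set. It consists of a vertex of $K$ and shortest paths in $H[K]$ from this vertex to a neighbour of each $C_i$, so it has at most $2p\rho+1$ vertices. Otherwise $H[K]$ contains two disjoint balls of radius $\rho$, and one of them is not heavy. Let $N_i$ be the ball of radius $i$ with the same centre. Since $(1+1/R)^\rho\geq2^{m+L}>\beta(V(G))$, there is an $i<\rho$ with $\beta(N_{i+1}\setminus N_i)\leq\beta(N_i)/R$. We add $N_{i+1}\setminus N_i$ to $D$. The next heavy component avoids $N_i$. So the balls charged in this way are disjoint, which gives the bound on $\beta(D)$.

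Apply this to the components of $G$, and recursively to the components that remain. There are at most $L$ levels, and the graphs on one level are disjoint. The deleted vertices thus have total weight at most $L\beta(V(G))/R=\beta(V(G))/(16k)$. Placing each set $S$ as a path above the forests of the remaining components gives an elimination forest of depth $L\cdot\rho^{\Oof(1)}$.
\end{proof}

A set $Z$ usually has many good members in these lists. For counting we must single out one of them, in a way that can be checked with little information about $Z$. A \emph{test} is an integer function $g$ on vertices together with one of the requirements $g(Z)\leq0$ and $g(Z)>0$.

\begin{lemma}\label{lem:tests}
Given $g_1,\dots,g_m\colon V\to\{0,\dots,M\}$, one can assign to each $j\in[m]$ a list of $\log m$ tests, whose functions have absolute value at most $mM$, such that every $Z\subseteq V$ passes all tests of exactly one index $j$. This index satisfies $g_j(Z)\leq\frac1m\sum_ig_i(Z)$.
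\end{lemma}

\begin{proof}
Start with the interval $[m]$ and repeatedly divide the current interval into halves $J_0$ and $J_1$. With $g=\sum_{i\in J_0}g_i-\sum_{i\in J_1}g_i$, continue in $J_0$ if $g(Z)\leq0$ and in $J_1$ otherwise. The average of $g_i(Z)$ over the current interval never increases. The tests of $j$ are the comparisons that lead to~$j$.
\end{proof}

\section{Subexponential Algorithms on Classes Excluding a Minor}\label{sec:algorithm}

We now solve local problems. Fix an alphabet $\Sigma$ and subsets $\Sigma_i\subseteq\Sigma$ for $i$ in a finite set $I$. A labelling $f$ is \emph{cohesive} if $G[f^{-1}(\Sigma_i)]$ has at most one component for each $i\in I$. Given semiring elements $\omega(v,a)$, the weight of $f$ is $\prod_{v\in\dom f}\omega(v,f(v))$.

\begin{theorem}\label{thm:local}
For fixed $h$, the sum of the weights of all cohesive solutions of a local problem with bound $k$ on a $K_h$-minor-free graph $G$ can be computed in time $2^{\Oof(\sqrt k\log^2k)}\cdot n^{\Oof(1)}$.
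\end{theorem}

The algorithm descends along an elimination forest and moves one vertex at a time to the boundary of the current subproblem. When the boundary contains too many labelled vertices, it is replaced by a few separators from Theorem~\ref{thm:spread}. Such a replacement is expensive, but it happens only about $\sqrt k$ times on each branch of the recursion.

\begin{proof}
We may assume that $k=\kappa^2\leq4n$ with $\kappa\geq2$. Let $m$ be as in Section~\ref{sec:sep} and $w$ as in Lemma~\ref{lem:forests}. Put $\sigma=6h^2\kappa$ and $b=51h^3k$, and let $t$ be the least positive integer with $2^t>m+w+bt$. Then $t=\Oof(\log k+\log\log n)$.

\medskip\noindent\emph{Calls.}
A \emph{call} is a tuple $(C,B,T,\GGG,f,r)$. Here the \emph{interior} $C$ and the \emph{boundary} $B$ are disjoint vertex sets, $T\subseteq B$, $\GGG$ is a list of integer functions on $V(G)$, $f$ is a labelling with domain in $B$, and $r\geq0$ is a \emph{budget} with $|f|+r\leq k$. An \emph{extension} is a labelling $e$ with $\dom e\subseteq C$ and $|e|\leq r$. It is \emph{valid} if $\bigl(e(v),\#_{f\cup e}(N(v))\bigr)\in A_v$ for all $v\in\dom e$. Its \emph{summary} consists of
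\begin{itemize}
\item the vector $\#_e(C)$, and the vectors $\#_e(N(v))$ for $v\in\dom f$;
\item the numbers $g(\dom e)$ for $g\in\GGG$;
\item for each $i\in I$, the partition of $f^{-1}(\Sigma_i)$ induced by the components of $G[(f\cup e)^{-1}(\Sigma_i)]$, and the number of these components that avoid $B$.
\end{itemize}
The call returns a table that gives, for each summary, the total weight of the valid extensions with this summary. The \emph{root call} has $C=V(G)$, $r=k$ and all other entries empty. The required sum can be read off its table.

\medskip\noindent\emph{Steps.}
Each call performs a \emph{step}, which offers one or more \emph{options}. An option consists of disjoint sets $S,D\subseteq B\cup C$, a list of tests, and \emph{parts} $(C_q,B_q,T_q)$. The following will hold.
\begin{enumerate}
\item[(a)] The sets $C_q$ are non-empty and partition $C\setminus(S\cup D)$, and no edge joins two of them. The set $B_q\subseteq B\cup S$ contains all neighbours of $C_q$ in $(B\cup S)\setminus D$.
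\item[(b)] Every $Z\subseteq B\cup C$ with $|Z|\leq k$ passes the tests of exactly one option. For this option, $Z\cap D=\emptyset$ and $|Z\cap S|\leq2\sigma$.
\end{enumerate}
There are three kinds of steps.

The root call performs the \emph{initial step}. Its options come from Lemma~\ref{lem:forests}. Option $j$ has $S=\emptyset$ and $D=D_j$, and its parts are the components of $G-D_j$, with $B_q=T_q=\emptyset$. The tests are given by Lemma~\ref{lem:tests} for the indicator functions of the sets $D_j$. The selected index has $|Z\cap D_j|\leq1/4$, so (b) holds. All calls below option $j$ use the elimination forest of $G-D_j$.

Any other call with $T=\emptyset$ and $|f|<4\sigma t$ performs an \emph{ordinary step}. Its interior will always be connected. There is one option, with no tests, $S=\{\topv(C)\}$ and $D=\emptyset$. The parts are the components of $G[C\setminus S]$, with $B_q=B\cup S$ and $T_q=\emptyset$.

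The remaining calls perform a \emph{cleaning step}. If $T=\emptyset$, we first set $T=B$ and say that a \emph{clean-up} begins. Apply Theorem~\ref{thm:spread} to $H=G[C\cup T]$ and $T$. Option $j$ has $S=S_j$ and $D=D_j$. For every component $K$ of $H-(S\cup D)$ that meets $C$, it has the part
\[
C_q=K\cap C,\qquad T_q=K\cap T,\qquad B_q=T_q\cup(B\setminus T)\cup S.
\]
This satisfies (a). Moreover $|T_q|\leq|T|/2$, and $C_q=K$ is connected if $T_q=\emptyset$. The tests are given by Lemma~\ref{lem:tests} for the functions $g_j$ that take the value $1$ on $S_j$, the value $4\sigma$ on $D_j$, and $0$ elsewhere. The average of $g_j(Z)$ is at most $2\sigma$, so the selected index satisfies (b).

\medskip\noindent\emph{Computing a table.}
We go through all options with $D\cap\dom f=\emptyset$, and through all labellings $f'$ with $\dom f'\subseteq S\cap C$, $|f'|\leq r$ and $|S\cap\dom(f\cup f')|\leq2\sigma$. Let $\GGG'$ be $\GGG$ extended by the functions in the tests of the option. For every part we make the call
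\[
\bigl(C_q,\ B_q,\ T_q,\ \GGG',\ (f\cup f')|_{B_q},\ r-|f'|\bigr).
\]
We merge the returned tables one at a time into a table of summaries relative to $f\cup f'$ and $\GGG'$. In a merge, count vectors, function values and numbers of components are added, partitions are joined, and weights are multiplied. We start with the summary of the empty labelling, of weight $1$, and discard entries with more than $r-|f'|$ labelled vertices. By (a), the result accounts exactly for the labellings $e'$ of at most $r-|f'|$ vertices of $C\setminus(S\cup D)$ that satisfy their local conditions in $f\cup f'\cup e'$.

Together with $f$ and $f'$, the summary of $e'$ determines whether the vertices of $\dom f'$ satisfy their local conditions, and whether $\dom(f\cup f'\cup e')$ passes the tests of the option. It also determines the summary of $f'\cup e'$ for the present call. If all conditions and tests hold, we multiply the entry by the weight of $f'$ and add it to the table under construction.

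Only valid extensions are produced in this way. Conversely, let $e$ be a valid extension. The set $Z=\dom(f\cup e)$ has size at most $k$. By (b), it passes the tests of exactly one option, and for this option $f'=e|_S$ is considered and $Z$ avoids $D$. So $e$ is produced exactly once, and the table is correct.

\medskip\noindent\emph{Chains of calls.}
Consider a chain of nested calls starting at the root. The vertices $\topv(C)$ of its ordinary steps are successively deeper in the elimination forest, so there are at most $w$ ordinary steps.

We claim that every clean-up ends, that is, reaches $T=\emptyset$, within $t$ steps, and that at its end $|B|\leq bt$ and $|f|\leq2\sigma t$. By induction, a clean-up begins with $|T|=|B|\leq bt+w<2^t$. Each step at least halves $T$, which proves the first assertion. The set $B\setminus T$ is initially empty, and each step adds to it at most $b$ vertices, of which at most $2\sigma$ are labelled. This proves the claim.

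An ordinary step increases $|f|$ by at most one, so a clean-up begins with $|f|=4\sigma t$. Hence all calls satisfy
\begin{equation}\label{eq:boundary}
|B|\leq w+2bt\qquad\text{and}\qquad|f|\leq6\sigma t.
\end{equation}
Before the first clean-up, and between two consecutive ones, ordinary steps label at least $2\sigma t$ vertices. Each of these reduces the budget by one. So the chain has at most $k/(2\sigma t)$ clean-ups, and therefore at most $k/(2\sigma)\leq\kappa$ cleaning steps. In particular, $\GGG$ contains at most $(\kappa+1)\log m=\Oof(\kappa t)$ functions.

\medskip\noindent\emph{Running time.}
We store the table of each call, so that no call is computed twice. The \emph{history} of a call is the sequence of the kinds of steps and of the option numbers on a chain leading to it. By the bounds above, the number of histories of calls below the root is at most
\[
m\,(w+1)^{\kappa+1}(m+1)^\kappa=2^{\Oof(\kappa t)}.
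\]
By induction on its length, a history gives rise to tuples $(C,B,T,\GGG)$ with pairwise disjoint interiors, and hence to at most $n$ of them. By \eqref{eq:boundary} there are $2^{\Oof(\kappa t^2)}$ choices for $f$ and $r$. So there are $2^{\Oof(\kappa t^2)}\cdot n$ calls.

A summary, also during merging, is described by $\Oof(\kappa t)$ integers of absolute value $2^{\Oof(t)}$, so each table has $2^{\Oof(\kappa t^2)}$ entries. A call has at most $m$ options, each with $2^{\Oof(\kappa t)}$ labellings $f'$ and at most $n$ parts. The total time is therefore $2^{\Oof(\kappa t^2)}\cdot n^{\Oof(1)}$. If $\log n\leq k$, then $t=\Oof(\log k)$. Otherwise $\kappa t^2=\Oof(\sqrt{\log n}\,(\log\log n)^2)$, and the first factor is $\Oof(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:cert}, and let $\omega(v,a)$ be the product of the $\omega_i(v)$ over all $i$ with $a\in\Sigma_i$. The cohesive solutions of the local problem correspond bijectively to the solutions of the first-order problem, with equal weights. Now apply Theorem~\ref{thm:local} with the bound~$ck$.
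\end{proof}

\section{The Parameter Dependence on Larger Classes}\label{sec:beyond}

The excluded minor was needed only for the cleaning steps. Without them we obtain the bound for polynomial expansion.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Reduce to a local problem by Theorem~\ref{thm:cert}, and call its bound $k$. Run the algorithm of Theorem~\ref{thm:local} with $\sigma=1$, but let every call below the root perform an ordinary step. Properties (a) and (b) hold, so the result is correct.

There are at most $m(w+1)$ histories below the root, and every boundary has at most $w$ vertices. Hence there are $(k\log n)^{\Oof(k)}\cdot n$ calls. The list $\GGG$ has $\log m$ functions, so a table has $k^{\Oof(k)}\cdot2^{\Oof(\log^2m)}$ entries. If $\log n\leq k^2$, the total time is $2^{\Oof(k\log k)}\cdot n^{\Oof(1)}$. Otherwise $(k\log n)^{\Oof(k)}\cdot2^{\Oof(\log^2m)}=\Oof(n)$, and the time is polynomial.
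\end{proof}

The first lower bound uses many disjoint paths that run along a common sequence of vertices of high degree. Selecting one of the paths can then impose an assignment on this sequence.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(1)]
Let $\CCC$ consist of the graphs whose vertices can be given integer \emph{positions}, with some vertices declared to be \emph{hubs}, as follows. The positions of adjacent vertices differ by at most one, each position has at most three hubs, and the other vertices induce a graph of maximum degree at most two.

In a depth-$r$ minor, a branch set spans at most $2r+1$ consecutive positions. The branch sets adjacent to it lie within a window of $6r+3$ positions, so at most $18r+9$ of them contain a hub. The branch sets without hubs induce a graph with at most as many edges as vertices. Thus $\nabla_r(\CCC)\leq18r+10$.

We colour hubs as \emph{literals} or \emph{selectors}. The formula $\phi(X)$ says that every selector has a neighbour in $X$, that every vertex of $X$ that is not a hub has all its neighbours in $X$, and that $X$ contains no two adjacent literals. There is no connectivity requirement. Suppose that this problem can be decided on $\CCC$ in time $2^{o(k)}\cdot n^d$.

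By ETH and the sparsification lemma~\cite{IPZ}, there is an $\eta>0$ such that 3-\textsc{Sat} with $M$ clauses cannot be solved in time $\Oof(2^{\eta M})$. Fix an integer $p>6\max\{d,1\}/\eta$. Take an instance with $M\geq p$ clauses and variables among $x_1,\dots,x_{3M}$, and divide the clauses into $p$ groups of size at most $\lceil M/p\rceil$. At each position $i\in[3M]$ put two adjacent literals $x_i$ and $\neg x_i$, and at each position $j\in[p]$ put a selector $z_j$. For each group $j$ and each assignment to the variables of this group that satisfies its clauses, add a path with one vertex at every position in $[3M]$. Join its vertex at position $j$ to $z_j$. For each assigned variable $x_i$, join its vertex at position $i$ to the literal that the assignment makes true.

The graph lies in $\CCC$ and has $\Oof(M\cdot2^{3M/p})$ vertices. A set satisfying $\phi$ contains a whole path from every group, together with its literals, and the assignments of these paths are consistent. Conversely, a satisfying assignment yields such a set of size at most $3Mp+3M+p=\Oof(M)$. Trying all sizes up to this bound solves 3-\textsc{Sat} in time $2^{o(M)}\cdot2^{\eta M/2}$, a contradiction.
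\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(2)]
We may assume that $f$ is non-decreasing. Let $\ell(N)$ be the largest $\ell\leq N$ such that $f(1),\dots,f(\ell^2)$ are at most $N$ and are computed within $N$ steps by a fixed algorithm, and let $\ell(N)=1$ if there is no such $\ell$. This function is computable in time polynomial in $N$ and tends to infinity. Let $\CCC$ contain, for every graph on $N$ vertices, the graph obtained by subdividing each edge $\ell(N)$ times.

For fixed $r$, all but finitely many members of $\CCC$ have $\ell(N)\geq4r+1$. In a depth-$r$ minor of such a graph, no two branch sets containing original vertices are adjacent, and all other branch sets have degree at most two. So $\CCC$ has bounded expansion.

Colour the original vertices. Let $\phi(X_1,X_2)$ say that $X_1$ consists of original vertices, that $X_2$ consists of subdivision vertices, and that all neighbours of vertices in $X_2$ lie in $X_1\cup X_2$. With $\ell=\ell(N)$, a solution with $k_1=q$ and $k_2=\ell\binom q2$ exists exactly if the original graph has a clique of size $q$. Here $k\leq q^2\ell\leq\max\{q^4,\ell^2\}$, so $f(k)\leq f(q^4)+N$. An algorithm with running time $f(k)\cdot n^{\Oof(1)}$ on $\CCC$ would thus make \textsc{Clique} fixed-parameter tractable.
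\end{proof}

\begin{proof}[Proof of Corollary~\ref{crl:dichotomy}]
If $\CCC$ excludes a minor, apply Theorem~\ref{thm:main}. Otherwise every graph of maximum degree three is a minor, and hence a topological minor, of a member of $\CCC$. So it belongs to~$\CCC$. Under ETH, \textsc{Independent Set} on these graphs cannot be solved in time $2^{o(n)}$~\cite{IPZ,JS}.
\end{proof}

\section{Conclusion}

We have determined the parameter dependence of the hardest first-order problems at three levels of sparsity, under standard assumptions. Up to logarithmic factors, the exponent is $\sqrt k$ for excluded minors and $k$ for polynomial expansion. For bounded expansion, and hence for nowhere dense classes, no computable bound covers all classes. The good behaviour of domination problems on nowhere dense classes found in~\cite{KRS} is therefore specific to those problems, and does not follow from their first-order definability.

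Several questions remain. We do not know whether the logarithmic factors in Theorems~\ref{thm:main} and~\ref{thm:poly} are necessary. Corollary~\ref{crl:dichotomy} gives the exact limit of subexponential time for classes closed under topological minors, but we have no characterisation for classes that are merely closed under subgraphs. Finally, Definition~\ref{def:problem} does not cover patterns that are part of the input, or objectives that count an unbounded number of vertices outside the solution, as in \textsc{Partial Dominating Set}. It would be interesting to extend the certificates of Section~\ref{sec:cert} to such counting terms.

\end{document}
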